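# Hamilton–Jacobi equations of first and second order in length spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamilton–Jacobi equations can be solved in length spaces when they depend on the gradient only through its norm. We ask which other evolution equations are determined by a distance alone, and we give the complete list. A local, order-preserving evolution on compact geodesic spaces that is regular on circles and stable under Gromov–Hausdorff convergence is the flow of an equation $\partial_tu=F(|\nabla u|,\Delta_\infty u)$. Every continuous $F$ that is nondecreasing in its second variable occurs exactly once. To prove this we develop a viscosity theory for the fully nonlinear second-order equations $\partial_tu=F(x,u,|\nabla u|,\Delta_\infty u)$. We obtain existence, uniqueness, stability and convergence of monotone schemes in every length space, with no measure, curvature bound or compactness.

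## 1. Introduction

In Euclidean space, the theory of viscosity solutions [9] treats Hamilton–Jacobi equations of first and second order,
$$\partial_tu=F(x,u,Du,D^2u),$$
in a single framework. It also has a converse. Alvarez, Guichard, Lions and Morel [1] proved that every regular, local, order-preserving and translation-invariant evolution is governed by such an equation.

In a metric space there is no gradient, but its norm can be replaced by the local slope
$$s[u](x)=\limsup_{y\to x}\frac{\max\{u(x)-u(y),0\}}{d(x,y)}.$$
First-order equations involving $|\nabla u|$ were solved in this setting by Ambrosio and Feng [2], Gangbo and Święch [11], and Giga, Hamamuki and Nakayasu [12]. Pointwise formulations are studied in [15, 16], and stability under perturbations of the space in [17, 18].

Recently, Salas, Tapia-García and Venegas [21] characterized the compact spaces in which the slope eikonal equations $s[u]=\ell$ are solvable. In these spaces the solutions are those of the associated geodesic space $(X,d_I)$. Their aim was to delimit what the slope can do, and they proposed the well-posedness of more complicated Hamilton–Jacobi equations as a further problem.

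Much less is known at second order when no measure is given. One available operator is the normalized infinity Laplacian, which in $\mathbb R^n$ is
$$\Delta_\infty u=|\nabla u|^{-2}\langle D^2u\,\nabla u,\nabla u\rangle .$$
Peres, Schramm, Sheffield and Wilson [20] solved $\Delta_\infty u=f$ in length spaces by a game, for $f\equiv0$ or $f$ bounded away from zero. A biased version and an eigenvalue problem are treated in [19, 14]. These are particular stationary equations. To our knowledge, even $\partial_tu=\Delta_\infty u$, studied in $\mathbb R^n$ by Juutinen and Kawohl [13], has no well-posedness theory in general length spaces.

The goal of this work is to determine which evolution equations make sense on all geodesic spaces, and to solve all of them.

### 1.1. A simple counterexample

Every compact geodesic space is a Gromov–Hausdorff limit of metric graphs. One could therefore try to define an equation on graphs and pass to the limit. This already fails for the heat equation with Kirchhoff conditions at the vertices.

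Let $X_n$ be the interval $[0,1]$ with $n$ loops of length $1/n$ attached at $0$. Then $X_n$ converges to $[0,1]$. Take the initial datum $\cos\pi x$, extended by $1$ on the loops. Its integral over $X_n$ is $1$, and the heat flow preserves integrals. If the solutions converged uniformly to the solution $e^{-\pi^2t}\cos\pi x$ on $[0,1]$, their integrals would converge to $e^{-\pi^2t}<1$. So stability is a real restriction on the equation.

### 1.2. Problem formulation and main contribution

A *correspondence* is a set $\mathcal R\subset X\times X'$ that projects onto both factors. Its *distortion* is the supremum of $|d(x,y)-d'(x',y')|$ over $(x,x'),(y,y')\in\mathcal R$. Let $\mathcal R_n\subset X\times X_n$ be correspondences with distortion tending to zero. We say that $f_n\to f$ *along* $\mathcal R_n$ if
$$\sup_{(x,x')\in\mathcal R_n}|f_n(x')-f(x)|\to0 .$$

**Definition 1.1.** A *metric evolution* assigns to each compact geodesic space $X$ a semigroup $(S_t^X)_{t\ge0}$ of maps on $C(X)$, with continuous orbits, such that the following hold.

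- **(A1) Comparison.** If $c\in\mathbb R$ and $u\le v+c$, then $S_t^Xu\le S_t^Xv+c$.
- **(A2) Stability.** If $u_n\to u$ along correspondences with distortion tending to zero, then $S_t^{X_n}u_n\to S_t^Xu$ along the same correspondences.
- **(A3) Locality.** If $\pi:Y\to X$ is a locally isometric covering, then $S_t^Y(u\circ\pi)=(S_t^Xu)\circ\pi$.
- **(A4) Regularity on circles.** There is a continuous map $\mathcal A:C^\infty(\mathbb R)\to\mathbb R$, depending only on the germ at $0$, such that for every smooth $\phi$ on a circle $\mathbb T=\mathbb R/L\mathbb Z$ and every $r$,
$$\lim_{t\downarrow0}\frac{S_t^{\mathbb T}\phi(r)-\phi(r)}t=\mathcal A\big(\phi(r+\cdot)\big).$$

Axiom (A3) follows from the usual infinitesimal form of locality (Remark 6.4). No generator is assumed to exist on any space other than a circle. Our main result is the following.

**Theorem 1.2.** *For every metric evolution there is a unique continuous function $F:[0,\infty)\times\mathbb R\to\mathbb R$, nondecreasing in the second variable, such that for every $X$ and every $u_0\in C(X)$ the function $S_t^Xu_0$ is the solution of*
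$$\partial_tu=F(|\nabla u|,\Delta_\infty u),\qquad u(\cdot,0)=u_0 .$$
*Conversely, every such $F$ defines a metric evolution.*

Solutions are understood as in Definition 3.1. Thus the slope and the infinity Laplacian are the only local quantities that a metric evolution can use.

**Corollary 1.3.** *Let $S$ be a metric evolution.*

1. *If, for some $K$, the value $S_tu(x)$ depends only on $u|_{B(x,Kt)}$, then the equation is $\partial_tu=H(|\nabla u|)$ with $H$ Lipschitz.*
2. *If $S_t(\beta\circ u)=\beta\circ S_tu$ for all increasing diffeomorphisms $\beta$ of $\mathbb R$, then it is the eikonal equation $\partial_tu=c|\nabla u|$.*
3. *If $S$ is linear on circles, then it is $\partial_tu=c\,\Delta_\infty u$ with $c\ge0$. If $S$ is linear on every space, then $S_t=\mathrm{Id}$.*

Both directions of Theorem 1.2 rest on a well-posedness theorem, which holds in much greater generality. Call a function $F(x,w,p,q)$ on $X\times\mathbb R\times[0,\infty)\times\mathbb R$ *admissible* if it has the following properties.

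- **(F1)** $F$ is bounded and uniformly continuous on $X\times K$ for each compact set $K$.
- **(F2)** $F$ is nonincreasing in $w$ and nondecreasing in $q$.
- **(F3)** For each $R$ there is a modulus $\omega_R$ such that
$$F(x,w,p,q_1)-F(y,w,p,q_2)\le\omega_R(r+rp)$$
whenever $|w|\le R$, $r,p>0$, $d(x,y)\le r$, and $q_1\xi^2-q_2\zeta^2\le\frac{9p}r(\xi-\zeta)^2$ for all $\xi,\zeta\in\mathbb R$.

Up to the constant, (F3) is the standard structure condition [9, (3.14)] in dimension one. It follows from (F2) when $F$ does not depend on $x$. Admissible functions include the Isaacs operators
$$\inf_a\sup_b\big\{\sigma_{ab}(x)^2q+g_{ab}(x)p-c_{ab}(x)w+f_{ab}(x)\big\}$$
with uniformly bounded, equi-Lipschitz coefficients and $c_{ab}\ge0$.

**Theorem 1.4.** *Let $X$ be any length space, let $F$ be admissible, and let $u_0$ be bounded and uniformly continuous.*

1. *The equation*
$$\partial_tu=F(x,u,|\nabla u|,\Delta_\infty u)\tag{1.1}$$
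*has a unique solution on $X\times[0,\infty)$ with $u(\cdot,0)=u_0$. A subsolution that lies below a supersolution at time $0$ does so at all times.*
2. *Every monotone consistent scheme (Definition 4.1) converges to $u$, uniformly on $X\times[0,T]$ for each $T$.*
3. *Let $u_n$ be the solutions for data $(X_n,F_n,u_{0,n})$ of the same kind, and let $\mathcal R_n\subset X\times X_n$ be correspondences with distortion tending to zero. Suppose that $u_{0,n}\to u_0$ and $F_n\to F$ along $\mathcal R_n$, the latter locally uniformly in $(w,p,q)$. Then $u_n\to u$ along $\mathcal R_n$, locally uniformly in $t$.*

The space need not be complete, separable or locally compact. For example, the theorem applies to every normed space and to the Wasserstein space $\mathcal P_2(\mathbb R^n)$.

Several ingredients come from earlier work. Maxima over balls were used for the infinity Laplacian by Crandall, Evans and Gariepy [8]. Armstrong and Smart [5] proved uniqueness of infinity harmonic functions by comparing maxima and minima over concentric balls, and Liu and Wiranata [17] describe eikonal solutions through spheres. Our convergence proof adapts the method of Barles and Souganidis [6]. The axiomatic approach comes from [1]; see also [7] for the infinity Laplacian in the plane. The two new steps are a reduction of the Crandall–Ishii lemma to dimension one, valid in any length space, and a construction of coverings that compares an arbitrary geodesic space with an interval.

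**Outline of the manuscript.** Section 2 recalls the one-dimensional theory. Section 3 defines solutions and proves comparison, and Section 4 completes the proof of Theorem 1.4. Section 5 contains examples. Theorem 1.2 is proved in Section 6, and Section 7 relates our solutions to earlier notions.

## 2. Preliminaries

Throughout, $(X,d)$ is a length space, and BUC stands for bounded and uniformly continuous. For $r\ge0$ we put $B(z,r)=\{x:d(x,z)<r\}\cup\{z\}$. We will use the property
$$a,b>0,\quad d(x,z)<a+b\quad\Longrightarrow\quad B(x,a)\cap B(z,b)\ne\emptyset.\tag{2.1}$$
In particular, each point of $B(z,r+\delta)$ is within distance $\delta$ of $B(z,r)$.

Let $G:\mathbb R^4\to\mathbb R$ be continuous and nondecreasing in its last variable. For a bounded upper semicontinuous function $M$ on $\mathbb R\times(0,T)$, we write $\partial_tM\le G[M]$ if
$$\phi_t\le G(r,M,\phi_r,\phi_{rr})$$
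at every local maximum of $M-\phi$ with $\phi$ smooth. It suffices to test strict maxima. The inequality $\partial_tm\ge G[m]$ is defined symmetrically.

Suppose that $M-\phi$ has a local maximum at $(r_0,t_0)$, and put $(a,p,q)=(\phi_t,\phi_r,\phi_{rr})(r_0,t_0)$. By Taylor's formula and Young's inequality, for each $\eta>0$ there is $C$ such that, near $(r_0,t_0)$,
$$M(r,s)\le M(r_0,t_0)+p(r-r_0)+\tfrac{q+\eta}2(r-r_0)^2+\chi(s),\tag{2.2}$$
where $\chi(s)=a(s-t_0)+C(s-t_0)^2$.

A uniformly bounded sequence $M_n$ *hypo-converges* to $M$ if, at each point $\xi$, we have $\limsup M_n(\xi_n)\le M(\xi)$ for all $\xi_n\to\xi$, and $M_n(\xi_n)\to M(\xi)$ for some $\xi_n\to\xi$. The latter is called a recovery sequence. Every uniformly bounded sequence on $\mathbb R\times(0,T)$ has a hypo-convergent subsequence [10, Theorem 8.5], and the limit is upper semicontinuous.

We need two standard results. The first is in [9, Section 6]. The second is the parabolic Crandall–Ishii lemma [9, Theorem 8.3], applied to $M$ and $-m$.

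**Lemma 2.1.** *If $\partial_tM_n\le G_n[M_n]$, $M_n$ hypo-converges to $M$, and $G_n\to G$ locally uniformly, then $\partial_tM\le G[M]$.*

**Lemma 2.2.** *Let $\partial_tM\le G^+[M]$ and $\partial_tm\ge G^-[m]$. Suppose that $\Phi,\chi$ are smooth and that*
$$M(a,s)-m(b,s)-\Phi(a,b)-\chi(s)$$
*has a local maximum at $(\hat a,\hat b,t)\in\mathbb R^2\times(0,T)$. Put $Q=D^2\Phi(\hat a,\hat b)$. Then for each $\kappa>0$ there are $q_1,q_2\in\mathbb R$ with $\operatorname{diag}(q_1,-q_2)\le Q+\kappa Q^2$ and*
$$\chi'(t)\le G^+\big(\hat a,M(\hat a,t),\Phi_a,q_1\big)-G^-\big(\hat b,m(\hat b,t),-\Phi_b,q_2\big).$$

## 3. Comparison principle in length spaces

Fix an admissible $F$. For $z\in X$, $r\in\mathbb R$ and a bounded function $u$, define the *profiles*
$$M_zu(r,t)=\sup_{x\in B(z,|r|)}u(x,t),\qquad m_zu(r,t)=\inf_{x\in B(z,|r|)}u(x,t).$$
They are even in $r$, and they are continuous when $u$ is BUC. Put also
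$$F_z^+(r,w,p,q)=\sup_{x\in B(z,|r|)}F(x,w,|p|,q),$$
and define $F_z^-$ with an infimum. By (F1) and (2.1), the family $\{F_z^\pm:z\in X\}$ is locally bounded and equicontinuous on $\mathbb R^4$.

**Definition 3.1.** A BUC function $u$ on $X\times[0,T]$ is a *subsolution* of (1.1) if
$$\partial_tM_zu\le F_z^+[M_zu]\quad\text{on }\mathbb R\times(0,T),\quad\text{for every }z\in X.$$
It is a *supersolution* if $\partial_tm_zu\ge F_z^-[m_zu]$ for every $z$, and a *solution* if it is both. A solution on $X\times[0,\infty)$ is a function that is a solution on each $X\times[0,T]$.

A function $v$ is a supersolution exactly when $-v$ is a subsolution for $\check F(x,w,p,q)=-F(x,-w,p,-q)$. We refer to this as *duality*.

In proper spaces the definition has a local form with test functions.

**Proposition 3.2.** *Let $X$ be a proper geodesic space. A BUC function $u$ is a subsolution if and only if the following holds. Let $z\in X$, and let $\psi,\chi\in C^\infty(\mathbb R)$ with $\psi$ even and nondecreasing on $[0,\infty)$. If $u(y,s)-\psi(d(y,z))-\chi(s)$ has a local maximum at $(x,t)\in X\times(0,T)$, then*
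$$\chi'(t)\le F\big(x,u(x,t),\psi'(\rho),\psi''(\rho)\big),\qquad\rho=d(x,z).$$

*Proof.* Let $u$ be a subsolution. If $x\ne z$, take $z'$ on a geodesic from $z$ to $x$, with $\sigma=d(z',x)>0$ small. If $x=z$, take $z'=z$ and $\sigma=0$. Since $d(\cdot,z)\le d(\cdot,z')+\rho-\sigma$, the function
$$M_{z'}u(r,s)-\psi(|r|+\rho-\sigma)-\chi(s)$$
has a local maximum at $(\sigma,t)$, and $M_{z'}u(\sigma,t)=u(x,t)$. The test function is smooth near this point. Apply Definition 3.1 and let $\sigma\to0$.

Conversely, let $M=M_zu$ be tested from above at $(r_0,t_0)$, so that (2.2) holds. We may assume $r_0\ge0$. Then $p\ge0$, because $M$ is nondecreasing in $|r|$. Choose $x$ with $d(x,z)\le r_0$ and $u(x,t_0)=M(r_0,t_0)$.

If $p>0$, then $r_0>0$ and $d(x,z)=r_0$. Since $u(y,s)\le M(d(y,z),s)$, we can test $u$ at $(x,t_0)$ with centre $z$ and a function $\psi$ that agrees near $r_0$ with the quadratic in (2.2).

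If $p=0$, then $q\ge0$. Since $u(y,s)\le M(r_0+d(y,x),s)$, we can test with centre $x$ and $\psi(r)=(q+\eta)r^2/2$.

In both cases $a\le F(x,M(r_0,t_0),p,q+\eta)$. As $x$ lies in the closure of $B(z,r_0)$, letting $\eta\to0$ gives the required inequality. ∎

**Corollary 3.3.** *On a complete connected Riemannian manifold, a BUC viscosity subsolution of (1.1) in the usual sense is a subsolution in the sense of Definition 3.1. The same holds for supersolutions.*

In the usual definition, at a critical point of the test function, $\Delta_\infty$ is the largest eigenvalue of the Hessian for subsolutions and the smallest for supersolutions.

*Proof.* Consider a local maximum as in Proposition 3.2, and take $z',\sigma$ as in its proof. The function $\varphi=\psi(d(\cdot,z')+\rho-\sigma)$ is smooth near $x$ and touches $\psi(d(\cdot,z))$ from above there. If $\psi'(\rho)>0$, then $|\nabla\varphi|(x)=\psi'(\rho)$ and $\Delta_\infty\varphi(x)=\psi''(\rho)$. If $\psi'(\rho)=0$, then either $\rho=0$ or $\psi''(\rho)=0$, and in both cases $D^2\varphi(x)=\psi''(\rho)\,\mathrm{Id}$. So the usual inequality is the one in Proposition 3.2. ∎

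We prove comparison for sequences of approximate solutions. This will replace compactness in the rest of the paper.

**Definition 3.4.** A uniformly bounded sequence $u_n:X\times[0,T]\to\mathbb R$ is an *asymptotic subsolution* if it has the following property. Whenever $z_n\in X$ and, along a subsequence, $M_{z_n}u_n$ hypo-converges to $M$ and $F^+_{z_n}\to G$ locally uniformly, we have $\partial_tM\le G[M]$. Asymptotic supersolutions are defined by duality.

The property passes to subsequences. By Lemma 2.1, a constant sequence equal to a subsolution is an asymptotic subsolution.

**Theorem 3.5.** *Let $(u_n)$ be an asymptotic subsolution and $(v_n)$ an asymptotic supersolution. For $r\ge0$ and $t\in[0,T]$ put*
$$\Theta(r,t)=\lim_{k\to\infty}\sup\Big\{u_n(x,t')-v_n(y,s'):\ n\ge k,\ d(x,y)<r+\tfrac1k,\ |t'-t|<\tfrac1k,\ |s'-t|<\tfrac1k\Big\}.$$
*If $\Theta(0,0)\le0$, then $\Theta(0,t)\le0$ for all $t<T$.*

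*Proof.* Let $R$ bound $|u_n|$ and $|v_n|$. The function $\Theta$ is bounded and upper semicontinuous. Suppose that $\Theta(0,t_*)>0$ for some $t_*<T$. Choose $\gamma>0$ such that, with $\chi(t)=\gamma/(T-t)$, we have $\mu:=\Theta(0,t_*)-\chi(t_*)>0$.

*Step 1: penalization.* For $\varepsilon>0$ the function
$$\Theta(r,t)-\frac{r^4}{4\varepsilon}-\chi(t)$$
attains its maximum $\mu_\varepsilon\ge\mu$ over $[0,\infty)\times[0,T)$ at some point $(r_\varepsilon,t_\varepsilon)$. The numbers $\mu_\varepsilon$ converge monotonically as $\varepsilon\downarrow0$, and $\mu_{2\varepsilon}\ge\mu_\varepsilon+r_\varepsilon^4/(8\varepsilon)$. Hence
$$r_\varepsilon+r_\varepsilon^4/\varepsilon\to0.\tag{3.1}$$
Since $\limsup\Theta(r_\varepsilon,0)\le\Theta(0,0)\le0$, we have $t_\varepsilon>0$ for small $\varepsilon$. Fix such an $\varepsilon$ and write $(r,t)=(r_\varepsilon,t_\varepsilon)$.

*Step 2: reduction to the line.* Along a subsequence there are $x_n,y_n\in X$ and $t_n,s_n\to t$ such that $\limsup d(x_n,y_n)\le r$ and
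$$u_n(x_n,t_n)\to w_1,\qquad v_n(y_n,s_n)\to w_2,\qquad w_1-w_2=\Theta(r,t)>0 .$$
By (2.1) there are $z_n\in X$ and $a_n\to r/2$ with $x_n,y_n\in B(z_n,a_n)$. Pass to a further subsequence along which $M_{z_n}u_n$ and $-m_{z_n}v_n$ hypo-converge to functions $M$ and $-m$, and $F^\pm_{z_n}\to G^\pm$ locally uniformly. Then
$$\partial_tM\le G^+[M],\qquad\partial_tm\ge G^-[m].$$
The triangle inequality, applied along recovery sequences, gives
$$M(a,s)-m(b,s)\le\Theta(|a|+|b|,s)\quad\text{for all }a,b,s.$$
The choice of $z_n$ gives $M(r/2,t)\ge w_1$ and $m(-r/2,t)\le w_2$. Both must then be equalities. Therefore
$$M(a,s)-m(b,s)-\frac{(|a|+|b|)^4}{4\varepsilon}-\chi(s)\tag{3.2}$$
attains its maximum at $(r/2,-r/2,t)$.

*Step 3: the case $r=0$.* The maximum at $(0,0,t)$ persists if we replace the penalty in (3.2) by the larger function $\Phi=2(a^4+b^4)/\varepsilon$. Its gradient and Hessian vanish at the origin. Lemma 2.2 gives $q_1\le0\le q_2$ with
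$$\gamma/T^2\le\lim_n\big[F(z_n,w_1,0,q_1)-F(z_n,w_2,0,q_2)\big].$$
The right-hand side is nonpositive by (F2), so this case does not occur.

*Step 4: the case $r>0$.* Near $(r/2,-r/2)$ the penalty equals $\Phi=(a-b)^4/(4\varepsilon)$. At that point,
$$\Phi_a=-\Phi_b=p:=\frac{r^3}\varepsilon,\qquad Q=\frac{3p}r\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.$$
For $\kappa=r/(3p)$ we have $Q+\kappa Q^2=3Q$. Lemma 2.2 thus gives $q_1,q_2$ as in (F3), with
$$\gamma/T^2\le\lim_n\ \sup_{x,y\in B(z_n,r/2)}\big[F(x,w_1,p,q_1)-F(y,w_2,p,q_2)\big]\le\omega_R\big(r+r^4/\varepsilon\big).$$
The last inequality uses $w_1>w_2$, (F2) and (F3). For small $\varepsilon$ this contradicts (3.1). ∎

## 4. Existence and stability

We construct solutions from three-point schemes on the line. The values at the two neighbours are replaced by the supremum and the infimum over a ball.

**Definition 4.1.** A *monotone consistent scheme* consists of positive numbers $h_n,\tau_n\to0$ and functions $\Gamma_n:X\times\mathbb R^3\to\mathbb R$ with the following properties. Each $\Gamma_n$ is nondecreasing in its three real variables and bounded on $X\times K$ for compact $K$. Moreover,
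$$\Gamma_n\Big(x,\ w,\ w+h_np+\tfrac{h_n^2}2q,\ w-h_np+\tfrac{h_n^2}2q\Big)=w+\tau_n\big(F(x,w,|p|,q)+o(1)\big),$$
uniformly for $x\in X$ and $(w,p,q)$ in compact subsets of $\mathbb R^3$. Its approximations are $u_n(\cdot,t)=J_n^{\lfloor t/\tau_n\rfloor}u_0$, where
$$J_nv(x)=\Gamma_n\Big(x,\ v(x),\ \sup_{B(x,h_n)}v,\ \inf_{B(x,h_n)}v\Big).$$

**Lemma 4.2.** *Every admissible $F$ has a monotone consistent scheme.*

*Proof.* We use the Lax–Friedrichs construction. For $\xi\in\mathbb R^3$ let
$$\hat F_n(x,\xi)=\inf_{\xi'=(w',p',q')}\Big\{\max\big(F(x,w',|p'|,q'),-\sqrt n\big)+n\|\xi-\xi'\|_1\Big\}.$$
This function is $n$-Lipschitz in each real variable and nondecreasing in the last. For $\xi$ in a compact set $K$, only points $\xi'$ within $O(n^{-1/2})$ of $\xi$ matter. So $\hat F_n(x,w,p,q)\to F(x,w,|p|,q)$ uniformly on $X\times K$, by (F1).

Take $h=n^{-2}$ and $\tau=h^2/(4n)$, and put
$$\Gamma_n(x,w,w_+,w_-)=w+\tau\Big(\hat F_n(x,w,p,q)+\frac{nh}2q\Big),$$
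where $p=(w_+-w_-)/(2h)$ and $q=(w_++w_--2w)/h^2$. Consistency follows from $nh\to0$. The difference quotients of $\Gamma_n$ in $w_\pm$ are at least $\tau(-\frac n{2h}+\frac n{2h})=0$. Those in $w$ are at least $1-\tau(n+2n/h^2+n/h)\ge0$. ∎

**Lemma 4.3.** *Let $v$ be bounded, $z\in X$ and $r\in\mathbb R$. Suppose that $M_zv\le\phi$ at the points $r$ and $r\pm h_n$. Let $p$ and $q$ be the centred first and second difference quotients of $\phi$ at $r$, with step $h_n$. Then*
$$M_z(J_nv)(r)\le\phi(r)+\tau_n\big(F_z^+(r,\phi(r),p,q)+o(1)\big),$$
*where the error is uniform as long as $(\phi(r),p,q)$ stays bounded.*

*Proof.* By symmetry we may assume $r\ge0$. Write $h=h_n$ and let $x\in B(z,r)$. The ball $B(x,h)$ is contained in $B(z,r+h)$. It also meets $B(z,|r-h|)$: for $r>h$ this is (2.1), and for $r\le h$ it contains $z$. Monotonicity therefore gives
$$J_nv(x)\le\Gamma_n\big(x,\phi(r),\phi(r+h),\phi(r-h)\big).$$
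Apply consistency and take the supremum over $x$. ∎

*Proof of Theorem 1.4.* Comparison and uniqueness follow from Theorem 3.5 applied to constant sequences. Fix $T$ and a monotone consistent scheme, with approximations $u_n$.

*Step 1: bounds.* Let $C_0=1+\sup_x|F(x,0,0,0)|$. Apply Lemma 4.3 inductively with nonnegative constants $\phi$, and use (F2) and duality. For large $n$ this gives
$$|u_n(\cdot,t)|\le\|u_0\|_\infty+C_0t,\qquad t\le T.\tag{4.1}$$

Given $\eta\in(0,1)$, choose $K$ so that $\beta(r)=\eta+Kr^2/(1+r^2)$ satisfies
$$|u_0(x)-u_0(y)|\le\beta(d(x,y))\quad\text{for all }x,y.\tag{4.2}$$
We have $|\beta'|,|\beta''|\le2K$. Let $C_\eta-1$ bound $|F|$ on the set where $|w|\le\|u_0\|_\infty+K+2$ and $p,|q|\le2K$. For large $n$, induction with Lemma 4.3 gives, for every $z$,
$$M_z(J_n^ku_0)\le u_0(z)+\beta+C_\eta k\tau_n\quad\text{as long as }C_\eta k\tau_n\le1.$$
Evaluating at $r=0$ and using duality, we get
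$$|u_n(\cdot,t)-u_0|\le\eta+C_\eta t,\qquad t\le1/C_\eta.\tag{4.3}$$

*Step 2: $(u_n)$ is an asymptotic subsolution.* Let $M_n=M_{z_n}u_n$ hypo-converge to $M$, and let $F^+_{z_n}\to G$. Suppose that $M-\phi$ has a strict maximum, equal to $0$, at $(r,t)$ on a compact neighbourhood $U$. Then $c_n=\sup_U(M_n-\phi)\to0$. Choose $(r_n,t_n)\in U$ with $(M_n-\phi)(r_n,t_n)\ge c_n-\tau_n^2$. These points converge to $(r,t)$.

Apply Lemma 4.3 to $v=u_n(\cdot,t_n-\tau_n)$ and to the function $\phi(\cdot,t_n-\tau_n)+c_n$. We obtain
$$\phi(r_n,t_n)-\tau_n^2\le\phi(r_n,t_n-\tau_n)+\tau_n\big(G(r,M,\phi_r,\phi_{rr})+o(1)\big),$$
where the arguments of $G$ are evaluated at $(r,t)$. Dividing by $\tau_n$ proves the claim. By duality, $(u_n)$ is also an asymptotic supersolution.

*Step 3: convergence.* By (4.3), any two subsequences of $(u_n)$ satisfy the hypothesis $\Theta(0,0)\le0$ of Theorem 3.5. It follows that for $T'<T$,
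$$\sup\Big\{u_k(x,t)-u_l(y,s):\ k,l\ge N,\ d(x,y)\le\tfrac1N,\ |t-s|\le\tfrac1N,\ t,s\le T'\Big\}\to0$$
as $N\to\infty$. Indeed, otherwise we could extract two subsequences with $\Theta(0,t)>0$ for some $t\le T'$.

Hence $u_n$ converges uniformly on $X\times[0,T']$ to a BUC function $u$ with $u(\cdot,0)=u_0$. The profiles converge uniformly too. Taking $z_n=z$ in Definition 3.4 shows that $u$ is a solution. As $T$ is arbitrary, this and Lemma 4.2 prove parts 1 and 2. The solution inherits (4.1) and (4.3).

*Step 4: stability.* Now let $u_n$ be the solutions in part 3. By (4.1) they are uniformly bounded on $[0,T]$. Given $\eta$, choose $K$ so that $u_0$ satisfies (4.2) with $\beta-\eta/2$ in place of $\beta$. Then $u_{0,n}$ satisfies (4.2) for large $n$. So, for large $n$ and a constant $C_\eta$ independent of $n$,
$$|u_n(\cdot,t)-u_{0,n}|\le\eta+C_\eta t,\qquad t\le1/C_\eta.\tag{4.4}$$

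Define $\bar u_n(x,t)=\sup\{u_n(x',t):(x,x')\in\mathcal R_n\}$. Let $\delta_n\to0$ exceed the distortion of $\mathcal R_n$. If $(z_n,z_n')\in\mathcal R_n$, then
$$M_{z_n}\bar u_n(r,t)\le M_{z_n'}u_n(|r|+\delta_n,t),\qquad M_{z_n'}u_n(r,t)\le M_{z_n}\bar u_n(|r|+\delta_n,t).$$
Thus the two sequences of profiles have the same hypo-limits. In the same way, $(F_n)^+_{z_n'}-F^+_{z_n}\to0$ locally uniformly. By Lemma 2.1, $(\bar u_n)$ is an asymptotic subsolution on $X$.

Compare it with the constant sequence $u$, using (4.4) for the initial condition. Theorem 3.5 gives $\limsup_n\sup_{X\times[0,T']}(\bar u_n-u)\le0$. The lower bound follows by duality. ∎

A BUC function on $X$ solves a stationary equation if it is a time-independent solution of the corresponding evolution equation.

**Corollary 4.4.** *If $F$ is admissible and $\lambda>0$, then $\lambda u=F(x,u,|\nabla u|,\Delta_\infty u)$ has a unique BUC solution on $X$.*

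*Proof.* The function $F-\lambda w$ is admissible. If $v$ solves its evolution equation and $c\ge0$, then $v+ce^{-\lambda t}$ is a supersolution. By comparison, the solution maps are contractions of $\mathrm{BUC}(X)$ with constant $e^{-\lambda t}$. They commute, so they have a unique common fixed point. ∎

## 5. Examples and counterexamples

We write $P_t$ for the flow of $\partial_tu=\Delta_\infty u$.

**Example 5.1.** Let $f$ be BUC, of any sign. The recursion
$$u^{k+1}(x)=\frac12\Big(\sup_{B(x,h)}u^k+\inf_{B(x,h)}u^k\Big)+\frac{h^2}2f(x)$$
computes the values of tug-of-war with a finite horizon [4]. With $\tau=h^2/2$ it is a monotone consistent scheme for $F=q+f(x)$. So in every length space, and for every BUC terminal payoff, the values converge uniformly to the solution of $\partial_tu=\Delta_\infty u+f$. ◊

**Example 5.2.** If $H(x,w,p)$ is admissible, then so is $H+\varepsilon q$ for $\varepsilon>0$. By Theorem 1.4, the solutions of
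$$\partial_tu=H(x,u,|\nabla u|)+\varepsilon\Delta_\infty u$$
converge as $\varepsilon\to0$ to the solution of the first-order equation. The vanishing viscosity method is therefore available in every length space. ◊

The flow $P_t$ has the sharp smoothing of the heat equation on the line. The proof is a two-point argument in the spirit of [3]. The flow also satisfies Varadhan's formula, which recovers distance functions.

**Proposition 5.3.** *Let $u$ be BUC on a length space.*

1. *For $t>0$ we have $\operatorname{Lip}(P_tu)\le(\sup u-\inf u)/\sqrt{4\pi t}$.*
2. *If $u\ge0$ and $U=\{u>0\}\ne\emptyset$, then $-4t\log P_tu(x)\to d(x,U)^2$ as $t\downarrow0$.*

*Proof.* Let $Z$ be a standard Gaussian variable.

(1) Take $u^k$ from Example 5.1, with $f=0$ and $u^0=u$. Put
$$\theta_k(j)=\sup\{u^k(x)-u^k(y):y\in B(x,2jh)\},$$
so that $\theta_k(0)=0$. In $u^{k+1}(x)-u^{k+1}(y)$, pair the supremum at $x$ with the infimum at $y$, and the infimum at $x$ with the supremum at $y$. By (2.1),
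$$\theta_{k+1}(j)\le\tfrac12\theta_k(j+1)+\tfrac12\theta_k(j-1),\qquad j\ge1.$$
So $\theta_k(j)$ is at most $\sup u-\inf u$ times the probability that a simple random walk started at $j$ avoids $0$ for $k$ steps. Take $k=\lfloor2t/h^2\rfloor$ and $j=\lfloor d(x,y)/2h\rfloor+1$, and let $h\to0$. By the reflection principle and the central limit theorem, this probability tends to
$$\mathbb P\big(|Z|<d(x,y)/\sqrt{8t}\big)\le d(x,y)/\sqrt{4\pi t}.$$

(2) The profiles of $P_tu$ are bounded sub- and supersolutions of the heat equation on $\mathbb R$. We compare them with the Gaussian convolutions of their initial values. The upper profile at $x$ gives
$$P_tu(x)\le\|u\|_\infty\,\mathbb P\big(\sqrt{2t}\,|Z|\ge d(x,U)\big).$$
If $z\in U$, then $m_zu\ge c>0$ on some interval $[-\delta,\delta]$. The lower profile at $z$ gives
$$P_tu(x)\ge c\,\mathbb P\big(|d(x,z)+\sqrt{2t}\,Z|\le\delta\big).$$
Take logarithms, let $t\downarrow0$, and optimize over $z$. ∎

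**Example 5.4.** The flow $P_t$ is not linear on the flat torus $(\mathbb R/2\pi\mathbb Z)^2$. The coordinate projections map balls onto balls of the same radius, so composition with them preserves profiles. Together with Corollary 3.3 on the circle, this gives $P_t\cos x_i=e^{-t}\cos x_i$.

Now let $v=e^{-t}(\cos x_1+\cos x_2)$ and $z=(\pi,\pi)$. Then $M_zv(r,t)\le e^{-t}(r^2/2-2)$, with equality at $r=0$. If $v$ were a subsolution, we would get $2e^{-t}\le e^{-t}$. ◊

**Example 5.5.** Neither (A3) nor (A4) can be removed from Theorem 1.2. Let $c(X)$ be the Gromov–Hausdorff distance from $X$ to the family of circles. Then $P^X_{(1+c(X))t}$ satisfies (A1), (A2) and (A4). It agrees with $P_t$ on circles, but not on the torus.

Next consider the flow of $\partial_tu(x)=\sup_{B(x,1)}u-u(x)$. It satisfies (A1)–(A3), as Picard iteration in Duhamel's formula shows, but its generator is not local. ◊

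## 6. Proof of Theorem 1.2

The proof has three steps. We first show that locality and stability force invariance under certain maps that are far from being coverings. We then use these maps to compare any space with an interval. Finally, this comparison gives the inequalities of Definition 3.1.

Fix a metric evolution $S$. By (A1) it commutes with the addition of constants. By (A2), applied to constant sequences, it commutes with isometries.

In this section a *graph* is a finite connected simple graph with at least one edge, all of whose edges have the same length $h$. We regard it as a geodesic space. A *homomorphism* sends vertices to vertices and maps each edge isometrically onto an edge.

**Definition 6.1.** A homomorphism $\pi:Y\to X$ is a *folding* if $Y$ is covered by the images of homomorphisms $\sigma:X\to Y$ with $\pi\circ\sigma=\mathrm{Id}$. We call these maps *sections*.

**Lemma 6.2.** *If $\pi:Y\to X$ is a folding, then $S_t^Y(u\circ\pi)=(S_t^Xu)\circ\pi$ for all $u\in C(X)$.*

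*Proof.* We show that $\pi$ is a limit of coverings. Let $\sigma_1,\dots,\sigma_k$ be sections whose images cover $Y$. Let $V_n\subset X$ consist of the vertices and of the points that divide each edge into $n$ equal parts.

For each triple $(v,i,j)$ with $v\in V_n$, $i<j$ and $\sigma_i(v)=\sigma_j(v)$, attach to $X$ a loop of length $1/n$ at $v$. Call the resulting space $X_n$. The map $c_n:X_n\to X$ that collapses the loops has distortion at most $1/n$.

To define $Y_n$, start from the $k$ sheets $X\times\{1,\dots,k\}$. For each triple $(v,i,j)$ and each $l$, add an arc of length $1/n$ from $(v,l)$ to $(v,l')$, where $l'$ is the image of $l$ under the transposition $(i\,j)$. Sending these arcs to the corresponding loop defines a $k$-sheeted locally isometric covering $\pi_n:Y_n\to X_n$.

Define $g_n:Y_n\to Y$ by $g_n(x,l)=\sigma_l(x)$, and let it be constant on each added arc. This is consistent because $\sigma_i(v)=\sigma_j(v)$. The map $g_n$ is onto, it does not increase lengths, and
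$$\pi\circ g_n=c_n\circ\pi_n.\tag{6.1}$$

If $\sigma_i(x)=\sigma_j(x')$, then $x=x'$. Moreover, either $x$ is a vertex or the two sections agree on the whole edge containing $x$. In both cases they agree at a point of $V_n$ within distance $h/n$ of $x$. So any two points in a fibre of $g_n$ are joined by a path of length $O(1/n)$.

If $Y$ has $e$ edges, a geodesic of $Y$ consists of at most $e+2$ pieces, each contained in one edge. Each piece lifts isometrically to a sheet, and we can join consecutive lifts by the short paths just found. Thus $Y_n$ is connected, and $g_n$ has distortion $O(1/n)$.

By (6.1) and (A3),
$$S_t^{Y_n}(u\circ\pi\circ g_n)=\big(S_t^{X_n}(u\circ c_n)\big)\circ\pi_n.$$
By (A2), the left-hand side is $S_t^Y(u\circ\pi)\circ g_n+o(1)$, uniformly. By (A2) and (6.1), the right-hand side is $(S_t^Xu)\circ\pi\circ g_n+o(1)$. Since $g_n$ is onto, the lemma follows. ∎

**Proposition 6.3.** *Let $X$ be a compact geodesic space, $z\in X$, $L>\operatorname{diam}X$ and $I=[0,L]$. Let $u\in C(X)$ and $\phi\in C(I)$ satisfy*
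$$u(x)\le\phi(r)\quad\text{whenever }d(x,z)\le r\le L.$$
*Then $S_t^Xu(x)\le S_t^I\phi(r)$ for the same pairs $(x,r)$ and all $t\ge0$.*

*Proof. Step 1: bipartite graphs.* Suppose first that $X$ is a bipartite graph with edge length $h=L/N$, and that $z$ is a vertex. Put $\delta(x)=d(x,z)/h$. This integer changes by exactly $1$ between adjacent vertices. Regard $I$ as a path with $N$ edges.

Let $Y$ have as vertices the pairs $(x,j)$, where $x$ is a vertex of $X$ and
$$\delta(x)\le j\le N,\qquad j\equiv\delta(x)\pmod 2 .$$
Join $(x,j)$ to $(x',j+1)$ when $x$ and $x'$ are adjacent. The maps $(x,j)\mapsto x$ and $(x,j)\mapsto jh$ define homomorphisms $\pi_1:Y\to X$ and $\pi_2:Y\to I$. We claim that both are foldings.

For $0\le j\le N$, the pair $(x,j)$ is a vertex exactly when some walk of $j$ steps leads from $z$ to $x$. Each walk $z=x_0,x_1,\dots,x_N$ gives a section $jh\mapsto(x_j,j)$ of $\pi_2$. These sections cover $Y$, and they all pass through $(z,0)$. So $Y$ is connected and $\pi_2$ is a folding.

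Now consider an edge from $(x,j)$ to $(x',j+1)$. For a vertex $y$ of $X$, let $\nu(y)\in\{N-1,N\}$ have the parity of $\delta(y)$, and put
$$f(y)=\min\{j+d(x,y)/h,\ \nu(y)\}.$$
Both terms are at least $\delta(y)$, have the parity of $\delta(y)$, and change by exactly $1$ along edges. The same is then true of $f$. Hence $y\mapsto(y,f(y))$ is a section of $\pi_1$. It contains the given edge, since $f(x)=j$ and $f(x')=j+1$. This proves the claim.

We have $d(\pi_1(\cdot),z)\le\pi_2$ at the vertices of $Y$. Both sides are affine on edges, so the inequality holds everywhere. Therefore $u\circ\pi_1\le\phi\circ\pi_2$. By (A1) and Lemma 6.2,
$$S_t^Xu(x)\le S_t^I\phi(jh)\quad\text{for every vertex }(x,j)\text{ of }Y.\tag{6.2}$$

*Step 2: general spaces.* Let $N$ be large, let $h=L/N$, and let $V\subset X$ be a finite $h^2$-net containing $z$. Join distinct points $v,v'\in V$ with $d(v,v')\le2h$ by a path of two edges of length $h$, through a new vertex. Attach also one pendant edge at $z$. This gives a bipartite graph $(X_N,d_N)$, and
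$$d\le d_N\le\frac d{1-h}+2h\quad\text{on }V\times V.$$
For the upper bound, cut a geodesic into pieces of length at most $2h-2h^2$ and move the cut points to $V$. In particular, $X_N$ is connected and has diameter less than $L$ for large $N$.

Relate $x\in X$ to $y\in X_N$ when both lie within distance $h$ of the same point of $V$. These correspondences have distortion $O(h)$. Let $u_N$ equal $u$ on $V$, be affine on each two-edge path, and be constant on the pendant edge. Then $u_N\to u$ along the correspondences. By uniform continuity of $\phi$, there are $\varepsilon_N\to0$ with
$$u_N(y)\le\phi(r)+\varepsilon_N\quad\text{whenever }d_N(y,z)\le r\le L.$$

Let $d(x,z)\le r\le L$, and choose $v_N\in V$ within distance $h^2$ of $x$. Since $d_N(v_N,z)\to d(x,z)$, we can choose $j_N$ with $j_Nh\to r$ such that $(v_N,j_N)$ is a vertex of the graph $Y$ associated with $X_N$. By (6.2),
$$S_t^{X_N}u_N(v_N)\le S_t^I\phi(j_Nh)+\varepsilon_N.$$
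Let $N\to\infty$ and use (A2). ∎

*Proof of Theorem 1.2. Step 1: the function $F$.* We argue as in [1]. By (A1), $\mathcal A$ is unchanged by adding constants. Suppose that $\phi\le\psi$ near $0$, with equality at $0$. Multiplying by a nonnegative cutoff gives ordered functions on a circle with the same germs. So $\mathcal A(\phi)\le\mathcal A(\psi)$, by (A1) and (A4).

It follows that the continuous function $\tilde F(p,q)=\mathcal A(r\mapsto pr+qr^2/2)$ is nondecreasing in $q$. It also follows that, for every smooth $\phi$ and every $\eta>0$,
$$\tilde F\big(\phi'(0),\phi''(0)-\eta\big)\le\mathcal A(\phi)\le\tilde F\big(\phi'(0),\phi''(0)+\eta\big).$$
Since $S$ commutes with reflections, $\tilde F$ is even in $p$. Hence $\mathcal A(\phi)=F(|\phi'(0)|,\phi''(0))$ for a function $F$ as in the statement.

*Step 2: orbits are solutions.* Let $u(\cdot,t)=S_t^Xu_0$, which is BUC on each $X\times[0,T]$. Fix $z\in X$ and let $M=M_zu$ be tested from above at $(r_0,t_0)$, so that (2.2) holds.

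Take $L>\max\{|r_0|,\operatorname{diam}X\}$ and $\mathbb T=\mathbb R/2L\mathbb Z$. The restriction of $M(\cdot,t)$ to $[-L,L]$ is an even continuous function on $\mathbb T$. The map $r\mapsto|r|$ from $\mathbb T$ to $[0,L]$ is a folding of a cycle with four edges onto a path with two edges. Proposition 6.3 and Lemma 6.2 therefore give
$$M(r,t+s)\le S_s^{\mathbb T}\big[M(\cdot,t)\big](r),\qquad|r|\le L,\quad s,t\ge0.\tag{6.3}$$

Since $M$ is bounded, (2.2) provides a smooth function $\psi$ on $\mathbb T$ with
$$\psi(r_0)=M(r_0,t_0),\qquad\psi'(r_0)=p,\qquad\psi''(r_0)=q+\eta,$$
such that $M(\cdot,t)\le\psi+\chi(t)$ on $\mathbb T$ for $t$ near $t_0$. By (6.3) and (A1), for small $s>0$,
$$\psi(r_0)\le S_s^{\mathbb T}\psi(r_0)+\chi(t_0-s).$$
Subtract $\psi(r_0)$, divide by $s$ and use (A4). This gives $a\le F(|p|,q+\eta)$. Letting $\eta\to0$ shows that $u$ is a subsolution.

The family $v\mapsto-S_t(-v)$ is also a metric evolution, and its function is $-F(p,-q)$. By duality $u$ is a supersolution. So $u$ is the unique solution given by Theorem 1.4.

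*Step 3: the converse.* Let $F$ be as in the statement. It is admissible on every space. By Theorem 1.4, its solutions form a semigroup with continuous orbits that satisfies (A1) and (A2). A locally isometric covering maps $B(y,r)$ onto $B(\pi(y),r)$, by lifting of paths. So composition with it preserves profiles, and (A3) holds.

Let $\phi$ be smooth on a circle and let $\eta>0$. Choose a smooth $g$ with $|g-F(|\phi'|,\phi'')|\le\eta$. For small $t$, the functions $\phi+t(g+2\eta)$ and $\phi+t(g-2\eta)$ are a classical supersolution and a classical subsolution. Corollary 3.3 and comparison give $|S_t\phi-\phi-tg|\le2\eta t$ for small $t$. Hence (A4) holds with $\mathcal A(\phi)=F(|\phi'(0)|,\phi''(0))$. This also shows that the evolution determines $F$. ∎

*Proof of Corollary 1.3.* (1) Let $\phi,\psi$ be smooth on a circle and equal at $0$, and put $c=\sup_{B(0,Kt)}|\phi-\psi|$. Then $\min\{\phi,\psi+c\}=\phi$ on $B(0,Kt)$, so $S_t\phi(0)\le S_t\psi(0)+c$. Letting $t\downarrow0$ in the difference quotients gives $F(p,q)-F(p',q')\le K|p-p'|$.

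(2) Take $\phi(r)=r$ near $0$, and $\beta$ with $\beta'(0)=p>0$ and $\beta''(0)=q$. Differentiating $S_t(\beta\circ\phi)(0)=\beta(S_t\phi(0))$ at $t=0$ gives $F(p,q)=pF(1,0)$. The case $p=0$ follows by continuity.

(3) The function $F(|p|,q)$ is linear in $(p,q)$ and even in $p$, so it equals $cq$ with $c\ge0$. Thus $S_t=P_{ct}$. If $c>0$, this flow is not linear on the torus, by Example 5.4. ∎

**Remark 6.4.** The usual form of locality says that if two initial data correspond under an isometry between open sets, then their evolutions differ there by $o(t)$, locally uniformly. Together with (A1), this implies (A3). Indeed, the function
$$e(t)=\big\|S_t^Y(u\circ\pi)-(S_t^Xu)\circ\pi\big\|_\infty$$
is continuous and vanishes at $0$. By (A1) and compactness, $e(t+s)\le e(t)+o(s)$ for each $t$. Hence $e\equiv0$.

## 7. Comparison with other notions of solutions

By Corollary 3.3 and uniqueness, a BUC viscosity solution of the Cauchy problem on $\mathbb R^n$, or on a complete Riemannian manifold, is the solution of Theorem 1.4. For first-order equations in proper geodesic spaces, the test functions of Proposition 3.2 are among those of Gangbo and Święch [11]. So their BUC solutions also coincide with ours.

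We also recover the pointwise solutions of [15, 21]. Let $X$ be a compact geodesic space, let $\Omega\subset X$ be open, and let $u,\ell\in C(\Omega)$ with $\ell>0$. For $F=\ell(x)-p$, the local conditions of Proposition 3.2 and their duals read
$$\begin{aligned}\psi'(d(x,z))&\le\ell(x)&&\text{at local maxima }x\in\Omega\text{ of }u-\psi(d(\cdot,z)),\\ \psi'(d(x,z))&\ge\ell(x)&&\text{at local minima }x\in\Omega\text{ of }u+\psi(d(\cdot,z)).\end{aligned}\tag{7.1}$$
The next statement is a version of the equivalence theorem of [15].

**Proposition 7.1.** *Condition (7.1) holds if and only if $s[u]=\ell$ in $\Omega$.*

*Proof.* At a local maximum as in (7.1), moving towards $z$ shows that $s[u](x)\ge\psi'(d(x,z))$. At a local minimum, the triangle inequality gives $s[u](x)\le\psi'(d(x,z))$. So $s[u]=\ell$ implies (7.1).

Conversely, assume (7.1), and let $0<k<\ell<K$ on a closed ball $\overline B(x,3\rho)\subset\Omega$. For $0<\sigma\le\rho$ and $\eta>0$, the function $u+k\sqrt{\eta+d(\cdot,x)^2}$ has no local minimum in $B(x,\sigma)$. Letting $\eta\to0$, we find $y$ with $d(x,y)=\sigma$ and $u(x)-u(y)\ge k\sigma$. Hence $s[u](x)\ge k$.

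Now let $z\in B(x,\rho)$ and $0<\eta<\rho$. Choose $\psi$ with $\psi(0)=0$, $\psi'\le K$ on $[0,\rho]$, $\psi'\ge K$ on $[\eta,\infty)$, and $\psi(2\rho)$ larger than the oscillation of $u$ on $\overline B(x,3\rho)$. The maximum of $u-\psi(d(\cdot,z))$ on $\overline B(z,2\rho)$ must be attained in $B(z,\eta)$. Letting $\eta\to0$ gives $u(x)-u(z)\le Kd(x,z)$. Hence $s[u](x)\le K$. Finally, let $k$ and $K$ tend to $\ell(x)$. ∎

If $(X,d)$ is a compact eikonal space in the sense of [21], then $(X,d_I)$ is a compact geodesic space with the same topology and the same solutions of the slope eikonal equations [21, Sections 5 and 6]. All our results therefore apply to these spaces through $d_I$.

**Open questions.** We have treated equations on the whole space. Boundary value problems for (1.1) remain to be studied. It would also be interesting to classify the nonlocal evolutions that satisfy (A1)–(A3), such as the one in Example 5.5. Finally, Proposition 5.3 shows that $P_tu$ is Lipschitz, and one may ask for a metric form of differentiability.

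**Question 1.** Let $X$ be a compact geodesic space, $u\in C(X)$ and $t>0$. Is $s[P_tu]=s[-P_tu]$ at every point?
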